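# Fourier–Mukai duality for degenerations of abelian varieties of arbitrary torus rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Mukai's derived equivalence between an abelian scheme and its dual across a normal crossing boundary, with no restriction on the torus rank and no δ-regularity hypothesis. The result applies to the universal abelian variety over a full toroidal compactification of $\mathcal A_g(n)$, for every $g$ and all sufficiently divisible $n$. It also applies to every family after an alteration of the base, and to every semistable family over a curve. We construct an explicit kernel and deduce that minimal models of dual families are derived equivalent.

## 1. Introduction

We work over $\mathbb C$. Let $S$ be a smooth projective variety and $D=\bigcup D_i$ a simple normal crossing divisor. Let $A\to S\setminus D$ be a polarized abelian scheme of relative dimension $g$, with unipotent monodromy around $D$. Write $A'$ for its dual and $\mathcal P$ for the Poincaré bundle.

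Mukai [Muk] proved that $\mathcal P$ induces an equivalence $D^b(A)\simeq D^b(A')$. Does this equivalence extend over $D$? Such an extension is the central requirement in the theory of dualizable abelian fibrations [MSY, Axioms A and C]; see also [Bai, Question 1].

### Previous results

- Arinkin [Ar] and Melo–Rapagnetta–Viviani [MRV] extended the equivalence to compactified Jacobians of reduced planar curves. There are related results for compactified Pryms [P1, P2] and Hilbert schemes of elliptic surfaces (see [Bai]).
- For more general degenerate abelian schemes, Arinkin–Fedorov [AF] constructed a partial transform, with a non-proper dual.
- Bae–Molcho–Pixton [BMP, Theorem 1.5] extended the equivalence for the universal principally polarized abelian variety over the locus of **torus rank at most one**. Bae–Feusi–Iribar López–Molcho [BFIM] developed the resulting intersection theory on the same locus.

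The proofs in [Ar, MRV, BMP] use δ-regularity: the locus of torus rank at least $r$ has codimension at least $r$. The paper [BMP] ends by asking whether its construction extends to deeper degenerations, where this condition fails.

### New results

We treat three situations.

**(I)** $S$ is a curve.

**(II)** $A$ is principally polarized and has a full level-$n$ structure, where $n\ge3$ is a multiple of a constant $n_g$. One may take $n_g=4$ for $g\le 11$. This includes the universal family over any smooth projective toroidal compactification of $\mathcal A_g(n)$ with simple normal crossing boundary.

**(III)** $A$ is arbitrary, and $S$ has been replaced by the alteration constructed in Lemma 2.2.

A *minimal model* of $A$ is a terminal variety $V$, projective over $S$ and birational to $A$ over $S$, with $K_V$ nef over $S$. If $V$ has quotient singularities, $\mathcal V$ denotes its canonical smooth Deligne–Mumford stack.

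**Theorem 1.** *In cases (II) and (III), let $V$ and $V'$ be any $\mathbb Q$-factorial minimal models of $A$ and $A'$. They have abelian quotient singularities, and there is an $S$-linear equivalence*
$$D^b(\mathcal V)\simeq D^b(\mathcal V')$$
*whose kernel restricts to $\mathcal P$ over $S\setminus D$.*

*In case (I), such an equivalence exists for any two minimal models with quotient singularities. In particular, every smooth projective Kulikov model of $A$ is derived equivalent to every smooth projective Kulikov model of $A'$.*

Theorem 1 follows from an explicit construction.

**Theorem 2.** *In cases (I)–(III) there are smooth proper Deligne–Mumford stacks $X,X',W$ extending $A$, $A'$ and $A\times_{S\setminus D}A'$. They are semistable over $S$, and their canonical bundles are pulled back from $S$. The projections extend to flat maps $p:W\to X$ and $q:W\to X'$, and $\mathcal P$ extends to a line bundle $\mathcal L$ on $W$ such that*
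$$\Phi=Rq_*\bigl(p^*(-)\otimes\mathcal L\bigr):D^b(X)\longrightarrow D^b(X')$$
*is an equivalence. In case (II) one may take $X'=X$.*

On suitable singular models the kernel has the same form as Arinkin's.

**Theorem 3.** *There are crepant contractions $X\to\bar X$ and $X'\to\bar X'$ to normal Deligne–Mumford stacks that are flat local complete intersections over $S$, with the following property. The bundle $\mathcal P$ extends to a maximal Cohen–Macaulay sheaf on $\bar X\times_S\bar X'$, flat over both factors, which induces an equivalence $D^b(\bar X)\simeq D^b(\bar X')$.*

We do not treat Alexeev's singular family at level one, or the additional support axioms of [MSY].

### Method

We present the degeneration as a quotient of an open subset of a resolved product of Tate chains. The open subset is selected by a real affine space $\Lambda$. Full faithfulness can be tested at torus-fixed points, and each of these lies at a vertex of $\Lambda$. The transform turns the position of a vertex into a restriction on weights. For two different vertices, these restrictions force all Ext groups to vanish. This argument replaces Arinkin's dimension estimate.

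Quotients of products of Tate chains go back to Hausel and Proudfoot (see [MW]); degenerations defined by shifted hyperplane arrangements are described in [EGS]. Using a line bundle on a resolution of the fibre product as the kernel is an idea of [BMP]. Lemma 3.4 is an elementary case of the quantization theorem of Teleman and Halpern-Leistner [HL].

From now on all functors are derived.

## 2. Degenerations and splittings

### 2.1. Uniformization and Mumford's construction

We use the following standard facts [Mum; FC, Chapters II, III, VI; KKN]. See [EGS] for an analytic account.

Fix $s\in S$ and a small polydisc $\Omega$ centred at $s$, with coordinates $t_1,\dots,t_d$. Number the components through $s$ so that $D_i=\{t_i=0\}$ for $1\le i\le k$.

**(U1)** There are lattices $Y=Y_s$ and $M=M_s$, whose common rank is the torus rank at $s$. Put
$$N=\operatorname{Hom}(M,\mathbb Z),\qquad T=\operatorname{Hom}(M,\mathbb C^*),\qquad T'=\operatorname{Hom}(Y,\mathbb C^*).$$
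There are dual families $A_0,A_0'$ of polarized abelian varieties over $\Omega$, an extension $\tilde G$ of $A_0$ by $T$, and an extension $\tilde G'$ of $A_0'$ by $T'$. There are also a homomorphism $c:Y\to\tilde G(\Omega)$ and pairings $B_i:Y\times M\to\mathbb Z$, which we view as maps $Y\to N$.

Over $\Omega\setminus D$ we have $A=\tilde G/Y$, where $y$ acts by $c(y)\prod t_i^{B_i(y)}$. Likewise $A'=\tilde G'/M$, with the transposed pairings.

**(U2)** The polarization gives an injection $\lambda:Y\to M$. The forms $B_i(\,\cdot\,,\lambda\,\cdot\,)$ are symmetric and positive semidefinite, with positive definite sum.

At a nearby point $s'$, one divides $Y$ and $M$ by the common kernels of the $B_i$ with $s'\in D_i$, and divides $\tilde G,\tilde G'$ by the same kernels. In particular, on the open stratum of $D_i$ there are local systems $Y_i,M_i,N_i$, with $N_i\subset N$ near $s$. The pairing $B_i$ is nondegenerate on $Y_i\times M_i$ and is the logarithm of the monodromy around $D_i$.

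**(U3)** Let $\tilde{\mathcal P}$ be the pullback to $\tilde G\times_\Omega\tilde G'$ of the Poincaré bundle of $A_0$. Then $\mathcal P$ is the quotient of $\tilde{\mathcal P}$ by commuting actions of $Y$ and $M$.

An element $y$ acts as $\prod t_i^{B_i(y)}\in T$ composed with a lift of translation by $c(y)$. This lift is defined over all of $\Omega$, commutes with $T$, and is semi-invariant under $T'$ with character $y$. The action of $M$ is symmetric. We normalize signs so that, when $A_0=0$, sections of $\mathcal P$ are the functions satisfying
$$f(y\cdot z,w)=w^yf(z,w),\qquad f(z,x\cdot w)=z^xf(z,w).$$

**(M)** Consider the cone
$$\mathcal C_s=\Bigl\{(\nu,\tau)\in N_{\mathbb R}\times\mathbb R^k_{\ge0}:\ \nu\in\sum_{\tau_i>0}N_{i,\mathbb R}\Bigr\},$$
on which $y$ acts by adding $\sum\tau_iB_i(y)$ to $\nu$. Take a $Y$-invariant rational fan with support $\mathcal C_s$ and finitely many orbits of cones. It defines a toric partial compactification of $\tilde G$, on which $Y$ acts freely and properly discontinuously, with quotient proper over $\Omega$. Fans that are compatible as $s$ varies give a proper toroidal algebraic space over $S$ extending $A$. We call it a *Mumford model*.

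### 2.2. Splittings

**Definition 2.1.** A *splitting* consists of finite sets $E_i$ and, for $e\in E_i$, homomorphisms of local systems $m_e:Y_i\to\mathbb Z$ and $\ell_e:M_i\to\mathbb Z$ such that:

1. $B_i=\sum_{e\in E_i}m_e\otimes\ell_e$;
2. for each $s$, with $E_s=\bigsqcup_{s\in D_i}E_i$, the images of the injections $m:Y_s\to\mathbb Z^{E_s}$ and $\ell:M_s\to\mathbb Z^{E_s}$ span the same real subspace.

A splitting is *even* if $m_e=\ell_e\circ\lambda$ and each $E_i$ is a disjoint union of pairs $\{e,\bar e\}$ with $\ell_{\bar e}=-\ell_e$.

The equality $m_e=\ell_e\circ\lambda$ implies condition 2. We will prove Theorems 2 and 3 whenever a splitting exists.

**Lemma 2.2.** *A splitting exists in case (I). An even splitting exists in cases (II) and (III).*

*Proof.* Over a curve, Smith normal form gives $B_i=\sum_j d_j\,m_j\otimes\ell_j$ with $d_j>0$, where $(m_j)$ and $(\ell_j)$ are integral bases. Repeat the $j$-th term $d_j$ times.

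In general, the monodromy of $Y_i$ is finite, since it preserves a definite form. A level structure of level at least $3$ makes it trivial, by Minkowski's lemma. Then $M_i$ is constant too.

By diagonalization over $\mathbb Q$, every rational positive semidefinite form has a positive multiple that is a sum of squares of integral linear forms. For integral forms in $g$ variables, one multiplier $s_g$ works for all of them. Indeed, by reduction theory they lie, up to $GL_g(\mathbb Z)$, in finitely many rational polyhedral cones, whose integral points form finitely generated monoids. For $g\le11$ one can take $s_g=2$ [CS].

Put $n_g=2s_g$. In case (II), $B_i$ is divisible by $n$, so $B_i/2$ is a sum of integral squares. Take each of the linear forms together with its negative.

For (III), first trivialize the $3$-torsion by a finite étale cover, and choose a simple normal crossing compactification mapping to $S$. Diagonalization gives an integer $h>0$ such that every $hB_i$ is a sum of terms $(\ell\circ\lambda)\otimes\ell$ with $\ell\in N_i$. Kawamata's covering theorem [K1, Theorem 17] gives a smooth finite cover, ramified to order $2h$ along each $D_i$, on which the reduced boundary has simple normal crossings. This replaces $B_i$ by $2hB_i$. Again take each linear form with its negative. ∎

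## 3. Products of Tate chains

### 3.1. The spaces $Z_J$

A *coloured set* is a finite set $J=J_1\sqcup\dots\sqcup J_k$. Write $i(e)$ for the colour of $e$.

The hyperplanes $u_e\in\mathbb Z$ and $u_e-u_f\in\mathbb Z$ cut $\mathbb R^{J_i}$ into unimodular simplices, called *alcoves*. The cones over the alcoves define a smooth toric scheme, locally of finite type over $\mathbb A^1$. Let
$$Z_J\longrightarrow\mathbb A^k$$
be the product of these schemes. This map is semistable: locally the $t_i$ are products of disjoint sets of coordinates.

We write $z_e,t_i$ for the torus coordinates and $u_e,\tau_i$ for the corresponding coordinates on the fan. The torus $\mathbb T_J=\mathbb G_m^J$ acts on $Z_J$. So does $\mathbb Z^J$, by the translations $z_e\mapsto t_{i(e)}^{n_e}z_e$.

For one element and one colour we get the Tate chain $C\to\mathbb A^1$. Its central fibre is a chain of rational curves $C_n$, $n\in\mathbb Z$. Each $e\in J$ gives a projection $Z_J\to C$.

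For $e\notin J$ of colour $i$, the map $Z_{J\cup e}\to Z_J$ is a flat family of nodal curves. To see this, work over a maximal affine toric chart of $Z_J$. There the monomials $t_i^n$ and $t_i^nz_f$, for $n\in\mathbb Z$ and $f\in J_i$, are totally ordered by divisibility. List them as $(\mu_j)_{j\in\mathbb Z}$. The preimage of the chart is covered by the charts
$$\xi_j\eta_j=\mu_{j+1}/\mu_j,\qquad \xi_j=z_e/\mu_j,\quad \eta_j=\mu_{j+1}/z_e.\tag{3.1}$$

**Lemma 3.1.** *For subsets $J,K$ of a coloured set, the map*
$$f:Z_{J\cup K}\to Z_J\times_{Z_{J\cap K}}Z_K$$
*is proper, and $f_*\mathcal O=\mathcal O$.*

*Proof.* By (3.1), the target is obtained from a smooth toric scheme by repeatedly adjoining variables $\xi,\eta$ whose product is a monomial. It is therefore normal and toric. The map $f$ is a toric subdivision. ∎

For $a\in\mathbb R$, let $\lfloor a\rceil=\{n\in\mathbb Z:|n-a|\le\frac12\}$. This set has one or two elements, and
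$$a<\tilde a\quad\Longrightarrow\quad\max\lfloor a\rceil\le\min\lfloor\tilde a\rceil.\tag{3.2}$$

Let $C(a)\subset C$ be the complement of the curves $C_n$ with $n\notin\lfloor a\rceil$. For $a\in\mathbb R^J$, let $Z_J(a)$ be the open set whose $e$-th projection lies in $C(a_e)$ for every $e$. If $\lfloor a_e\rceil=\{n\}$, the coordinate $z_e/t_{i(e)}^n$ gives an isomorphism
$$\{\text{preimage of }C(a_e)\}\cong Z_{J\setminus e}\times\mathbb G_m.\tag{3.3}$$

### 3.2. The toric transform

Let $P(u,v)$ be the function that is affine on the alcoves of $\mathbb R^2$ and equals $uv$ on $\mathbb Z^2$. On $[n,n+1]\times[m,m+1]$,
$$P(u,v)=nv+mu-nm+\min(u-n,v-m).\tag{3.4}$$
It is symmetric and satisfies
$$P(u+n,v)=P(u,v)+nv\qquad(n\in\mathbb Z).\tag{3.5}$$

For $I\subset J$, let $I'$ be a copy of $I$ with the same colours. Write $w_e,v_e$ for $z_{e'},u_{e'}$. On $Z_{J\cup I'}$, let $\mathcal L_I$ be the toric fractional ideal of functions whose order along each ray $(u,v)$ is at least $\sum_{e\in I}P(u_e,v_e)$. It is an equivariant line bundle.

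Let $\mathcal D(Z_J)$ be the bounded derived category of $\mathbb T_J$-equivariant coherent sheaves with compact support over $t=0$. Using the projections
$$Z_J\xleftarrow{\ p\ }Z_{J\cup I'}\xrightarrow{\ q\ }Z_{(J\setminus I)\cup I'},$$
define
$$\Phi_I(G)=q_*(p^*G\otimes\mathcal L_I)^{\mathbb T_I}.\tag{3.6}$$

**Lemma 3.2.** *The functor $\Phi_I$ takes $\mathcal D(Z_J)$ to $\mathcal D(Z_{(J\setminus I)\cup I'})$. Moreover $\Phi_{I_1\sqcup I_2}\cong\Phi_{I_2}\Phi_{I_1}$.*

*Proof.* By Lemma 3.1, $q$ is proper on $p^{-1}(\operatorname{Supp}G)$. Hence $q_*(p^*G\otimes\mathcal L_I)$ is bounded and coherent. Its support is covered by the $\mathbb Z^{I'}$-translates of one quasi-compact open set, on which only finitely many $\mathbb T_I$-weights occur. By (3.5), translation by $n$ shifts these weights by $\pm n$. So the weight-zero summand is nonzero on only finitely many translates, and has compact support.

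The composition formula follows from flat base change, the projection formula, and Lemma 3.1 applied to $J\cup I_1'$ and $(J\setminus I_1)\cup I_1'\cup I_2'$. ∎

### 3.3. Weights

The *$e$-weights* of an equivariant complex on $Z_J$ are the weights of the $e$-th factor $\mathbb G_m$ on the derived fibres at the fixed points of that factor. The function $z_e$ has weight $1$.

**Lemma 3.3.** *Suppose that the $e$-th projection maps the support of $G\in\mathcal D(Z_J)$ to the node $C_n\cap C_{n+1}$. Then the $e'$-weights of $\Phi_J(G)$ lie in $\{n,n+1\}$.*

*Proof.* The functor $\Phi_{J\setminus e}$ is defined relative to the $e$-th Tate chain, so it preserves the hypothesis. By Lemma 3.2 it suffices to treat $\Phi_{\{e\}}$.

Let $x$ be a fixed point of the $e'$-th factor in the target. By (3.1), $x$ is a node of a fibre over $Z_{J\setminus e}$. Thus at $x$ the monomial $w_e$ is not a unit multiple of any $t_i^m$ or $t_i^mz_f$, where $i=i(e)$ and $f\ne e$.

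The fibre $Q=q^{-1}(x)$ is an infinite chain of rational curves. Its components corresponding to the monomials $t_i^mw_e$ are pairwise disjoint and are contracted by $p$. By (3.4), $\mathcal L=\mathcal L_{\{e\}}$ has degree one on each of them.

The other components form disjoint finite chains $Q_j$, $j\in\mathbb Z$, where $Q_j$ projects onto $C_j$. There is an equivariant exact sequence
$$0\to\bigoplus_{R\text{ contracted}}\mathcal O_R(-1)\to\mathcal L|_Q\to\bigoplus_j\mathcal L|_{Q_j}\to0.$$
The complex $p^*G$ is constant on each contracted curve, so the first term contributes no cohomology. By base change,
$$\Phi_{\{e\}}(G)|_x=\bigoplus_jR\Gamma(Q_j,p^*G\otimes\mathcal L)^{\mathbb T_{\{e\}}}.$$

The $e'$-th factor acts trivially on $Q_j$ and on $p^*G|_{Q_j}$. By (3.4), the local monomial generators of $\mathcal L$ along $Q_j$ have $w_e$-exponent $\partial P/\partial v=j$. So the $j$-th summand has weight $j$. By the support hypothesis, it vanishes unless $j\in\{n,n+1\}$. ∎

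**Lemma 3.4.** *Let $H$ be an equivariant perfect complex on $Z_J$ whose $e$-weights are all $\ge0$. If $\tilde a$ is obtained from $a\in\mathbb R^J$ by slightly increasing $a_e$, then restriction is an isomorphism*
$$R\Gamma(Z_J(a),H)^{\mathbb T_J}\xrightarrow{\ \sim\ }R\Gamma(Z_J(\tilde a),H)^{\mathbb T_J}.$$
*If the $e$-weights are all $\le0$, the same holds for slightly decreasing $a_e$.*

*Proof.* The two open sets are equal unless $a_e=n+\frac12$. In that case, work over an invariant affine chart of $Z_{J\setminus e}$. Then $Z_J(a)$ is the union of the charts (3.1) between $\mu=t_i^n$ and $\mu=t_i^{n+1}$. One obtains $Z_J(\tilde a)$ by removing the divisors $\{\eta_j=0\}$ in increasing order of $j$. Each is closed in what remains at that stage. It suffices to show that the corresponding local cohomology of $H$ has no weight-zero part.

Such a divisor has the form $\operatorname{Spec}R[\xi]$, where $R$ has weight $0$ and $\xi$ has weight $1$. The lowest weight in the cohomology of a bounded coherent graded $R[\xi]$-complex survives derived restriction to $\xi=0$. Hence the sections of $H|_{\eta=0}$ have weights $\ge0$.

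Local cohomology has an exhaustive filtration with quotients $\eta^{-r}H|_{\eta=0}$, $r\ge1$. Since $\eta$ has weight $-1$, all its weights are positive. The second assertion is symmetric. ∎

## 4. Construction of the models

For $a\in\mathbb R^E$ put $b(a)=\{e:a_e\in\frac12+\mathbb Z\}$. Call an affine subspace $\Lambda\subset\mathbb R^E$ *transverse* if the projection $\Lambda\to\mathbb R^{b(a)}$ is surjective for every $a\in\Lambda$. Put
$$U_\Lambda=\bigcup_{a\in\Lambda}Z_E(a).$$

Fix a splitting. Choose rational numbers $\phi_e$, for $e\in\bigsqcup_iE_i$, so that
$$\Lambda_s=\phi+m(Y_{s,\mathbb R})=\phi+\ell(M_{s,\mathbb R})\subset\mathbb R^{E_s}$$
is transverse for every $s$. It suffices that $\sum\kappa_e\phi_e\notin\frac12\mathbb Z$ for each of the finitely many primitive integral relations $\sum\kappa_em_e=0$ of minimal support.

For an even splitting we also require $\phi_{\bar e}=\phi_e$. This is possible because a minimal relation either is $m_e+m_{\bar e}=0$ or involves at most one element of each pair.

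Fix $s$, and write $E,\Lambda,U,\mathbb T$ for $E_s,\Lambda_s,U_{\Lambda_s},\mathbb T_{E_s}$.

**Lemma 4.1.** *The map $(u,\tau)\mapsto(\sum u_e\ell_e,\tau)$ is a bijection from the support of the fan of $U$ onto $\mathcal C_s$.*

*Proof.* This is a version of de Bruijn's multigrid construction. Fix $\tau$. The support consists of the cubes
$$u_e\in\tau_{i(e)}\operatorname{conv}\lfloor a_e\rceil\quad(e\in E),\qquad a\in\Lambda.\tag{4.1}$$
Identify $M_{\mathbb R}$ with the direction space of $\Lambda$. Our map then restricts the linear form $\langle u,\cdot\rangle$ to this space.

Suppose that $u$ and $\tilde u$, in the cubes of $a$ and $\tilde a$, have the same image. Then $\sum(\tilde u_e-u_e)(\tilde a_e-a_e)=0$. Every term is nonnegative by (3.2). So $\tilde u_e=u_e$ unless $\tilde a_e=a_e$ and $e\in b(a)$. The forms $\ell_e$ with $e\in b(a)$ are independent by transversality. Hence $u=\tilde u$.

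For surjectivity, put $\vartheta(a)=\max_{n\in\mathbb Z}(na-n^2/2)$. Its subdifferential at $a$ is $\operatorname{conv}\lfloor a\rceil$. Given $(\nu,\tau)\in\mathcal C_s$, consider the convex function on $M_{\mathbb R}$
$$x\longmapsto\sum_e\tau_{i(e)}\vartheta(\phi_e+\ell_e(x))-\langle\nu,x\rangle.\tag{4.2}$$
It is invariant under the common kernel of the $\ell_e$ with $\tau_{i(e)}>0$, and grows quadratically modulo that kernel. It therefore has a minimum. At a minimum, $\nu=\sum u_e\ell_e$ with $u$ as in (4.1). ∎

The $\ell_e$ define a surjection $\mathbb T\to T$. Set
$$\tilde X=[(\tilde G\times_{\mathbb A^k}U)/\mathbb T],$$
where $\mathbb T$ acts on $\tilde G$ through the inverse of this surjection. Stabilizers are finite by transversality, and trivial in codimension one. So $\tilde X$ is a smooth Deligne–Mumford stack, semistable over $\Omega$ and equal to $\tilde G$ over $\Omega\setminus D$.

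Let $y\in Y$ act by $c(y)$ on $\tilde G$ and by the translation $m(y)$ on $U$. Since $B_i=\sum m_e\otimes\ell_e$, this extends the action in (U1). By Lemma 4.1, the coarse space of $\tilde X$ is given by a simplicial fan as in (M). Put $X_\Omega=\tilde X/Y$.

These local models glue. Multiplying $t_i$ by a unit does not change them. Where $t_i\ne0$, the factor $Z_{E_i}$ is a trivial torus bundle and cancels against $\mathbb T_{E_i}$. By (U2), what remains is the construction at the nearby point. The resulting isomorphisms extend the identity of $A$, so they satisfy the cocycle condition.

We obtain the canonical stack $X$ of a Mumford model. All its ray generators satisfy $\sum\tau_i=1$. Hence an invariant relative volume form on $\tilde G$ generates $\omega_{X/S}$ over $\Omega$, and $\omega_X$ is pulled back from $S$.

Interchanging $m$ and $\ell$ gives a model $X'$ of $A'$, built from the **same** open set $U$. In case (II), the polarization identifies $X$ with $X'$.

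The direct sum of the two splittings is a splitting of $A\times A'$, indexed by $E\cup E'$. Let $W$ be the corresponding model. It is built from $U_{\Lambda\times\Lambda}\subset Z_{E\cup E'}$, which is the preimage of $U\times_{\mathbb A^k}U$. The maps $p$ and $q$ are flat by (3.1).

On the cover $\tilde W$, put $\tilde{\mathcal L}=\tilde{\mathcal P}\otimes\mathcal L_E$. The character $w^y$ has order $\sum m_e(y)v_e$ along a ray $(u,v)$. By (3.5) and (U3), the action of $Y$ therefore extends to $\tilde{\mathcal L}$. The same holds for $M$. The quotient line bundles agree on overlaps as extensions of $\mathcal P$. They define $\mathcal L$, which is algebraic by GAGA.

It remains to show that $\Phi$ is an equivalence.

## 5. Passing to the uniformization

Let $\mathcal D(\tilde X)$ be the bounded derived category of $T$-equivariant coherent sheaves with compact support in the fibre over $s$. Such objects and their Ext groups depend only on the infinitesimal neighbourhoods of that fibre, where all spaces and actions are algebraic.

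Let $\rho_!:\mathcal D(\tilde X)\to D^b(X)$ forget the linearization and push forward along the covering. For $\gamma=(y,x)\in Y\times M$, put $\gamma F=y_*F\otimes x$, where $x$ twists the linearization. There is a canonical identification $\rho_!\gamma F=\rho_!F$. Adjunction for the covering and decomposition into $T$-weights give
$$\operatorname{Ext}^*(\rho_!F,\rho_!\tilde F)=\bigoplus_{\gamma\in Y\times M}\operatorname{Ext}^*_{\mathcal D(\tilde X)}(F,\gamma\tilde F).\tag{5.1}$$

Using the projections from $\tilde W$, define
$$\hat F=\tilde q_*(\tilde p^*F\otimes\tilde{\mathcal L}),\qquad \tilde\Phi(F)=\hat F^{\,T}.$$

**Lemma 5.1.** *We have $\tilde\Phi(F)\in\mathcal D(\tilde X')$ and $\Phi\rho_!\cong\rho'_!\tilde\Phi$. The functor $\Phi$ is bijective on the left side of (5.1) if and only if $\tilde\Phi$ is bijective on every summand on the right.*

*Proof.* The map $\tilde q$ is proper on the support of $\tilde p^*F$, so $\hat F$ is coherent. By base change, $\hat F$ with its $M$-action is the pullback of $\Phi\rho_!F$ to $\tilde X'$.

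Decompose $\hat F=\bigoplus_{x\in M}\hat F_x$ under $T$. This sum is locally finite. By (U3), $M$ permutes the summands simply transitively. The action of $M$ on the fibre over $s$ is cocompact, so $\hat F_0$ has compact support. Also $\Phi\rho_!F=\rho'_!\hat F_0$, naturally in $F$.

Twisting $F$ by $x\in M$ only reindexes the summands of $\hat F$. It therefore translates $\hat F_0$ by $\pm x$. Translating $F$ by $y\in Y$ leaves $\hat F$, its grading and its $M$-action unchanged, and twists its $T'$-linearization by $\pm y$, again by (U3).

Thus $\tilde\Phi(\gamma F)=\gamma^\dagger\tilde\Phi(F)$, where $\gamma\mapsto\gamma^\dagger$ is an isomorphism $Y\times M\to M\times Y$. By construction, $\Phi$ carries the canonical identification for $\gamma$ to the one for $\gamma^\dagger$. So, in the decompositions (5.1) for $X$ and $X'$, the map induced by $\Phi$ is the direct sum of the maps induced by $\tilde\Phi$. ∎

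We first apply this to products of elliptic curves.

**Proposition 5.2.** *For every coloured set $J$, the functor $\Phi_J:\mathcal D(Z_J)\to\mathcal D(Z_{J'})$ is fully faithful.*

*Proof.* Take an elliptic surface $\mathcal E\to\mathbb P^1$ with a section, whose singular fibres are irreducible nodal curves. Let $o\in\mathbb P^1$ be a critical value. Over $(\mathbb P^1)^k$, form the product of one copy of $\mathcal E$ for each $e\in J$, pulled back from the factor $i(e)$.

The coordinate functions give a splitting, and hence a model $X_J$. At $(o,\dots,o)$ its uniformization is $Z_J$, and $\tilde\Phi=\Phi_J$. By Lemma 5.1, it suffices to prove that $\Phi$ is an equivalence for $X_J$.

As in Lemma 3.2, $\Phi$ is a composite of transforms along diagrams
$$X_{K\cup e}\longleftarrow X_{K\cup\{e,e'\}}\longrightarrow X_{K\cup e'}.$$
The outer spaces are the same flat family over $X_K$. Its fibres are elliptic curves or cycles of rational curves.

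Put $\theta(z)=\sum_n(-1)^nt^{n(n-1)/2}z^n$. The function
$$\frac{\theta(z/w)}{\theta(z)\,\theta(1/w)}$$
satisfies the functional equations in (U3) and has order $uv$ along the ray $(u,v)$. So, up to a pullback from the base, the line bundle of the elementary transform is $\mathcal O(\Delta-0_e-0_{e'})$. Here $\Delta$ is the closure of the diagonal, and $0_e,0_{e'}$ are pulled back from the zero section of $\mathcal E$.

The divisor $\Delta$ maps isomorphically to the relative diagonal in $X_{K\cup e}\times_{X_K}X_{K\cup e'}$. By Lemma 3.1, $\mathcal O(-\Delta)$ pushes forward to the ideal of that diagonal.

For a flat projective family of Gorenstein genus-one curves with trivial dualizing sheaf, this ideal induces an equivalence [HLS, Proposition 2.16]. The assertion is étale local on the base, so it applies to our proper family. The transform given by $\mathcal O(\Delta)$ is adjoint to this equivalence, up to a shift and a line bundle from the base. It is therefore an equivalence too. ∎

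## 6. Proof of Theorem 2

### 6.1. The key toric statement

Call $a\in\Lambda$ a *vertex* if $\Lambda\to\mathbb R^{b(a)}$ is bijective. Write $b=b(a)$, and $\lfloor a_e\rceil=\{n_e\}$ for $e\notin b$. By (3.3),
$$Z_E(a)=Z_b(a)\times\mathbb T_{E\setminus b}.$$

Consider the points of $Z_E(a)$ over $t=0$ whose $e$-th projection is the node of $C(a_e)$ for every $e\in b$. They form a closed subset of $U$. Let $\mathcal D_a$ be the category of bounded equivariant coherent complexes on $U$ supported on this subset. The product decomposition identifies $\mathcal D_a$ with a full subcategory of $\mathcal D(Z_b)$.

Let $\Psi$ be the transform (3.6) for $I=J=E$, computed on the diagram $U\leftarrow U_{\Lambda\times\Lambda}\to U$. On the target we identify $E'$ with $E$.

**Proposition 6.1.** *For vertices $a,\tilde a$ and objects $G\in\mathcal D_a$, $\tilde G\in\mathcal D_{\tilde a}$, the map*
$$R\mathrm{Hom}_{[U/\mathbb T]}(G,\tilde G)\to R\mathrm{Hom}_{[U/\mathbb T]}(\Psi G,\Psi\tilde G)$$
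*is an isomorphism.*

*Proof.* **Step 1: the weights of $\Psi G$.** Let $\mathrm{pr}_b:Z_E\to Z_b$ be the projection. Where $u_e=n_e$ for $e\notin b$, we have $P(u_e,v_e)=n_ev_e$. There $\mathcal L_E=\mathcal L_b\cdot\prod_{e\notin b}w_e^{n_e}$. Using (3.3), and Lemma 3.1 for $b\cup b'$ and $E'$, we obtain functorially
$$\Psi G=\Bigl(\mathrm{pr}_b^*\Phi_b(G)\otimes\prod_{e\notin b}w_e^{n_e}\Bigr)\Big|_U.\tag{6.1}$$

The complex in parentheses is defined on all of $Z_E$. **For every $e$, its $e$-weights lie in $\lfloor a_e\rceil$.** For $e\in b$ this is Lemma 3.3. For $e\notin b$ it is immediate from the formula.

**Step 2: a constructible complex on $\Lambda$.** The hyperplanes $x_e\in\frac12+\mathbb Z$ cut $\Lambda$ into bounded polytopes. Let $\Pi$ be the set of their relatively open faces, with the quotient topology from $\Lambda$. A face is determined by the sets $\lfloor x_e\rceil$ for any point $x$ in it.

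A point of the central fibre $U_0$ also determines such sets: for each $e$, take the indices of the curves $C_n$ containing its $e$-th projection. By transversality, every choice of nonempty subsets of the $\lfloor x_e\rceil$ is realized at a point of $\Lambda$ near $x$. We thus get a continuous map $U_0\to\Pi$. The preimage of the smallest open neighbourhood of the face of $x$ is $Z_E(x)\cap U_0$.

Let $H$ be an equivariant perfect complex whose support in $U$ lies in $U_0$, over finitely many faces. Push $H$ forward to $\Pi$, take invariants, and pull back to $\Lambda$. This gives a compactly supported constructible complex $\mathcal S_H$ with
$$(\mathcal S_H)_x=R\Gamma(Z_E(x),H)^{\mathbb T},\qquad R\Gamma(\Lambda,\mathcal S_H)=R\Gamma(U,H)^{\mathbb T}.\tag{6.2}$$
The second equality is the usual computation of cohomology on a polyhedral complex from its face poset. The generization maps between stalks are the restriction maps.

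We apply this to $H=\mathcal Hom(\Psi G,\Psi\tilde G)$, extended to $Z_E$ by (6.1). It satisfies the support condition, because $\Phi_b(G)$ has compact support and $\Lambda\to\mathbb R^b$ is bijective.

**Step 3: $a\ne\tilde a$.** The supports of $G$ and $\tilde G$ are disjoint, so we must show that $R\Gamma(\Lambda,\mathcal S_H)=0$.

Put $\delta=\tilde a-a$, a nonzero vector parallel to $\Lambda$. By Step 1, the $e$-weights of $H$ lie in $\lfloor\tilde a_e\rceil-\lfloor a_e\rceil$. By (3.2), they are $\ge0$ if $\delta_e>0$ and $\le0$ if $\delta_e<0$. Apply Lemma 3.4 successively to the coordinates with $\delta_e\neq0$. It shows that
$$(\mathcal S_H)_x\longrightarrow(\mathcal S_H)_{x+\varepsilon\delta}$$
is an isomorphism for every $x\in\Lambda$ and all small $\varepsilon>0$.

Every line parallel to $\delta$ is therefore partitioned into half-open intervals on which the cohomology sheaves of $\mathcal S_H$ are constant. Only finitely many of these intervals meet the support. A half-open interval has no compactly supported cohomology, so $\mathcal S_H$ is acyclic on each such line. Proper base change for $\Lambda\to\Lambda/\mathbb R\delta$ gives the vanishing.

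**Step 4: $a=\tilde a$.** Now $H=\mathrm{pr}_b^*H_b$, where $H_b=\mathcal Hom(\Phi_bG,\Phi_b\tilde G)$. For $e\notin b$, all $e$-weights of $H$ are zero. Lemma 3.4 lets us move these coordinates away from $\frac12+\mathbb Z$. Then (3.3) shows that pullback is an isomorphism
$$R\Gamma(Z_b(x),H_b)^{\mathbb T_b}\xrightarrow{\ \sim\ }R\Gamma(Z_E(x),H)^{\mathbb T}.$$

So the bijection $\Lambda\to\mathbb R^b$ identifies $\mathcal S_H$ with the complex $\mathcal S_{H_b}$ constructed in the same way for $Z_b$. By (6.2), $\mathrm{pr}_b^*$ is bijective on $\operatorname{Ext}^*(\Phi_bG,\Phi_b\tilde G)$. Formula (6.1) and Proposition 5.2 finish the proof. ∎

### 6.2. From the toric statement to the equivalence

For a point $x$ of $X$, let $\mathcal O_x$ be the pushforward of $\mathcal O_{\operatorname{Spec}\mathbb C}$. Call a pair $(x,\tilde x)$ *bad* if
$$\operatorname{Ext}^*(\mathcal O_x,\mathcal O_{\tilde x})\to\operatorname{Ext}^*(\Phi\mathcal O_x,\Phi\mathcal O_{\tilde x})$$
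is not bijective.

The unit of the adjunction between $\Phi$ and its right adjoint is induced by a morphism of kernels on $X\times X$. The bad pairs are exactly the support of its cone. Thus they form a closed set, and $\Phi$ is fully faithful if this set is empty. Pairs over different points of $S$ are not bad, so fix $s$.

**Pairs of $T$-fixed points are not bad.** We have
$$[\tilde X/T]=A_0\times_{\mathbb A^k}[U/\mathbb T],$$
and similarly for $\tilde X'$ and $\tilde W$. Regard $A_0$ as an abelian scheme over $\hat{\mathcal O}_{S,s}$. Consider objects $K\boxtimes G$, where $G$ belongs to some $\mathcal D_a$ and $K\in D^b(A_0)$ is supported over $t_{k+1}=\dots=t_d=0$. This class of objects of $\mathcal D(\tilde X)$ is stable under $Y\times M$.

The Künneth formula gives
$$\tilde\Phi(K\boxtimes G)=\Phi_{A_0}(K)\boxtimes\Psi G,$$
where $\Phi_{A_0}$ is Mukai's equivalence. It also gives
$$R\mathrm{Hom}(K\boxtimes G,\tilde K\boxtimes\tilde G)=R\mathrm{Hom}(K,\tilde K)\otimes_{\mathbb C[t_1,\dots,t_k]}R\mathrm{Hom}(G,\tilde G),$$
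and the same formula for the transforms. By Proposition 6.1, $\tilde\Phi$ is fully faithful on this class. By Lemma 5.1, $\Phi$ is fully faithful on its image under $\rho_!$.

Now take a point of $\tilde X$ over $s$ that is $T$-fixed in the coarse space. Its $U$-coordinate lies over the face of some $a\in\Lambda$. The stabilizer of that coordinate is contained in $\mathbb T_{b(a)}$ and surjects onto $T$. Hence $a$ is a vertex, and the stabilizer is $\mathbb T_{b(a)}$.

Every simple sheaf at this point then has the form $K\boxtimes G$. For $K$, take the structure sheaf of a section of $A_0$ over $t_{k+1}=\dots=t_d=0$. For $G$, take the skyscraper at the corresponding fixed point of $Z_{b(a)}$, twisted by a character. Since $\mathcal O_x$ is a direct sum of simple sheaves, the claim follows.

**No pair is bad.** An element $h\in T=\operatorname{Hom}(M,\mathbb C^*)$ acts on $X_\Omega$. It also defines a flat line bundle $L_h$ on $X'_\Omega=\tilde X'/M$. By (U3),
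$$\Phi\circ h_*\cong L_h^{\pm1}\otimes\Phi.$$
So the bad pairs over $s$ are invariant under the diagonal action of $T$.

Suppose a bad pair exists, and lift it to $\tilde X\times\tilde X$. In the coarse space, the closure of its $T$-orbit lies in a product of two complete toric varieties. By Borel's fixed point theorem, this closure contains a pair of fixed points. That pair is bad, a contradiction. Hence $\Phi$ is fully faithful.

**The functor is an equivalence.** The construction is symmetric in $A$ and $A'$, so $\Phi^t=p_*(q^*(-)\otimes\mathcal L)$ is also fully faithful. The right adjoint of $\Phi$ is $\mathbb D_X\circ\Phi^t\circ\mathbb D_{X'}$, where $\mathbb D$ denotes Grothendieck duality. Thus $\Phi$ and its right adjoint are both fully faithful. This proves Theorem 2. ∎

## 7. Proof of Theorem 3

In §4, replace $Z_E$ by the fibre product over $\mathbb A^k$ of the $Z_{\{e\}}$. Replace $Z_{E\cup E'}$ by the fibre product of the $Z_{\{e,e'\}}$. The open sets and the bundle $\mathcal L_E$ used there are pulled back from these spaces.

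We obtain models $\bar X,\bar X',\bar W$ and a line bundle $\bar{\mathcal L}$ on $\bar W$. They are algebraic, since their charts are Kummer covers of Mumford models. The fan of $\bar X$ consists of the cones over the cubes (4.1), and its local equations are $\xi_e\eta_e=t_{i(e)}$. So $\bar X$ is normal and is a flat local complete intersection over $S$. The same holds for $\bar X'$. The maps $r:X\to\bar X$ and $r':X'\to\bar X'$ are crepant toroidal subdivisions.

Let $\bar{\mathcal P}$ be the pushforward of $\bar{\mathcal L}$ to $\bar X\times_S\bar X'$. For a single $e$, the map $Z_{\{e,e'\}}\to C\times_{\mathbb A^1}C$ is a small resolution of the nodes $\xi\eta=\xi'\eta'$. By (3.4), the line bundle has degree one on the exceptional curves. It has no higher direct images, and its direct image at a node is the ideal $(\xi,\xi')$.

This ideal is maximal Cohen–Macaulay. It is therefore flat over both smooth surfaces $C$, and flat over $\mathbb A^1$ with Cohen–Macaulay fibres. By the Künneth formula, $\bar{\mathcal P}$ is smooth-locally the exterior product of such sheaves over the base. Hence it is a maximal Cohen–Macaulay sheaf, flat over both factors.

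Let $\bar\Phi$ be the corresponding transform. The inverse of $\Phi$ is
$$p_*(q^*(-)\otimes\mathcal L^{-1}\otimes\omega_q)[g],$$
and $\omega_q$ is pulled back from $S$. Define $\bar\Theta$ by the same formula on $\bar W$. Both $\bar\Phi$ and $\bar\Theta$ preserve bounded coherent complexes, because $\bar W$ is flat and proper over both factors.

The proof of Lemma 3.1 applies to $W\to\bar W\times_{\bar X'}X'$ and to $W\to\bar W\times_{\bar X}X$. Hence
$$\Phi\,r^*\cong r'^*\,\bar\Phi,\qquad \Phi^{-1}r'^*\cong r^*\,\bar\Theta.$$
Since $r_*\mathcal O=\mathcal O$ and $r'_*\mathcal O=\mathcal O$, the pullbacks are fully faithful on quasi-coherent derived categories. Therefore $\bar\Phi$ and $\bar\Theta$ are inverse equivalences. ∎

## 8. Proof of Theorem 1

By Theorem 2 and symmetry, it suffices to construct an $S$-linear equivalence $D^b(\mathcal V)\simeq D^b(X)$ that is the identity over $S\setminus D$. We use a periodic version of wall-crossing in the secondary fan of Gelfand–Kapranov–Zelevinsky, together with the following theorem.

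**Theorem** (Kawamata [K2, Theorem 4.2]; see also [CIJS]). *Suppose that a cone is generated by primitive vectors that lie on an affine hyperplane missing the origin and satisfy exactly one linear relation. Its two triangulations give toric varieties related by a flop or a crepant divisorial contraction. Pull–push through the normalized fibre product of their canonical stacks is an equivalence.*

This functor is canonical, and the equivalence can be tested on skyscraper sheaves. So the theorem applies to any diagram $V_+\to V_0\leftarrow V_-$ that, locally over $V_0$, is trivial or is such a diagram times a smooth space.

### 8.1. Heights

Let $\epsilon_i$ be the standard basis of $\mathbb R^k$. Call the vectors $(\nu,\epsilon_i)$ with $\nu\in N_i$ *generators*. Their rays define the Néron model $\mathcal N$ of $A$ over $S\setminus\operatorname{Sing}D$. The local systems are constant, so the prime divisors of $\mathcal N$ over $D_i$ are indexed by $N_i/B_i(Y_i)$.

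A *height* is a $\mathbb Q$-line bundle on $\mathcal N$ whose restriction to $A$ is relatively ample. We use the polarized form of Mumford's construction [Mum; FC, Chapters III, VI; KKN, Part V], which says the following.

On the uniformization, a height is a pullback from $A_0$ twisted by a vertical divisor, with coefficients $h_i(\nu)$. Each $h_i$ is the sum of a positive definite quadratic form, a linear function and a $B_i(Y_i)$-periodic function. The function $h=(h_i)$ on the generators is well defined and $Y$-invariant modulo linear functions on $N_{\mathbb R}\times\mathbb R^k$. Its lower convex hull defines a Mumford model $V_h$, which is the relative Proj of the section algebra of the height.

A *cell* of $h$ is the set of generators on which $h$ agrees with a supporting linear function. Call $h$ *strict* if every generator spans a ray of its fan.

**Lemma 8.1.** *Every minimal model $V$ equals $V_h$ for a strict height $h$.*

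*Proof.* The coarse space of $X$ is toroidal, with Cartier boundary equal to the pullback of $D$. For a divisor over it centred in the boundary, the discrepancy equals the discrepancy for the toroidal pair plus the order of $D$. This is nonnegative. It is zero exactly for toroidal divisors along which $D$ has order one, that is, for the generators.

So this coarse space has canonical singularities and relatively trivial canonical class. By the negativity lemma it is crepant birational to $V$. Since $V$ is terminal, its prime divisors are exactly those of discrepancy zero. Hence $V$ and $\mathcal N$ are isomorphic in codimension one.

A relatively ample divisor on $V$ gives a line bundle on $\mathcal N$. On the generic abelian fibre it is big, hence ample. It is therefore a height $h$, and $V=V_h$. Every generator occurs as a divisor on $V$, so $h$ is strict. ∎

**The wall-crossing argument.** Suppose that $h^0$ and $h^1$ both have linearly independent cells. Join them by a segment. By compactness and uniform quadratic growth, only finitely many cells occur on or near the segment, up to translation, over a finite cover of $S$ by polydiscs.

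Let $\mathcal R$ be a space of perturbations. A linear relation among the generators of a cell gives a linear form on $\mathcal R$. Assume:

$(*)$ *If a cell occurring on the segment has $c$ independent relations, then their linear forms span a space of dimension at least $\min(c,2)$. The same holds for subsets of the cell.*

Translate the segment by a small general element of $\mathcal R$. The fans at its endpoints do not change. Cells with two or more relations no longer occur. Cells with one relation occur only at finitely many parameters, where the corresponding walls are crossed transversally. Kawamata's theorem at each wall gives the desired equivalence between the canonical stacks of $V_{h^0}$ and $V_{h^1}$.

It remains to find suitable $h^0$ and $h^1$ for $X$ and $V$, and to verify $(*)$.

### 8.2. Cases (II) and (III)

The splitting is even, so $\frac12B_i(Y_i)\subset N_i$. Consider the convex condition
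$$2h_i(\nu)<h_i(\nu+\zeta)+h_i(\nu-\zeta)\qquad\bigl(\nu\in N_i,\ 0\ne\zeta\in\tfrac12B_i(Y_i)\bigr).\tag{8.1}$$
It implies that distinct generators in a cell represent distinct prime divisors of $\mathcal N$. So $(*)$ holds on any segment whose endpoints satisfy (8.1), with $\mathcal R$ the space of $\mathbb Q$-divisors on $\mathcal N$ supported over $D$.

A strict height satisfies (8.1). Write $V=V_{h^1}$ as in Lemma 8.1. Every vertical prime divisor of $V$ is $\mathbb Q$-Cartier. So for each generator of a cone there is a linear function equal to one on that generator and zero on the others. The cells of $h^1$ are therefore independent. In particular, $V$ has abelian quotient singularities.

For $X$, let $f$ be the function that is linear on the cones of $U$ and takes the value
$$\sum_{e\in E_i}\Bigl(\frac{u_e^2}{2}-\phi_eu_e\Bigr)-\varepsilon\Bigl(\sum_{e\in E_i}u_e\Bigr)^2\tag{8.2}$$
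on the ray $(u,\epsilon_i)$. View $f$ as a function on $\mathcal C_s$ by Lemma 4.1.

Evenness gives $\sum_{E_i}m_e=\sum_{E_i}\phi_em_e=0$. So translation by $y$ changes (8.2) by $\langle\nu,\lambda y\rangle+\frac12B_i(y,\lambda y)$, where $\nu=\sum u_e\ell_e$. This is the transformation law of the symmetric $\mathbb Q$-line bundle defining the polarization.

The first term of (8.2) gives the Legendre transform of the sum in (4.2). It is convex, and its domains of linearity are the cones over the cubes. The second term is $Y$-invariant and strictly submodular on each cube, so its interpolation bends strictly across the alcove walls inside the cube. Hence $f$ is strictly convex for small rational $\varepsilon>0$.

We claim that $f$ satisfies (8.1). Otherwise the points $\nu\pm\zeta$ lie in the image of one cube, with $2\zeta=B_i(y)\neq0$. Then
$$B_i(y)=\sum_{e\in b}\alpha_e\ell_e,\qquad|\alpha_e|\le1,$$
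where $b\subset E_i$ contains at most one element of each pair. Evaluating on $\lambda y$ gives
$$\sum_{e\in E_i}m_e(y)^2\le\sum_{e\in b}|m_e(y)|\le\frac12\sum_{e\in E_i}m_e(y)^2,$$
which is impossible.

Let $h^0$ equal $f$ on the rays of $X$, and $f$ plus a small positive constant on the other generators. It is a height, it still satisfies (8.1), its cells are independent, and $V_{h^0}$ is the coarse space of $X$. The wall-crossing argument applies.

### 8.3. Case (I)

The boundary points can be treated separately. At one of them, any sum of a rational positive definite quadratic form, a linear function and a periodic function on $N$ defines a Mumford model by (M). The wall-crossing argument applies to these functions too, since it does not use projectivity of the intermediate models.

For the splitting of Lemma 2.2, the fan of $X$ is the cone over the alcove triangulation of $N$ in the basis $(\ell_j)$. It is induced by the strict function
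$$h^0(\nu)=\sum_j\nu_j^2+\sum_{j<j'}(\nu_j-\nu_{j'})^2.$$
By Lemma 8.1, $V=V_{h^1}$ with $h^1$ strict. Its cells are independent because $V$ has quotient singularities. Every function on the segment is strict, so no cell contains three collinear points of $N$.

Take $\mathcal R$ to be the space of quadratic polynomials. Given a subset of a cell, choose a maximal affinely independent subset of it, with barycentric coordinates $\beta_j$. Any further point $\nu$ has at least three nonzero coordinates. Its relation takes the value $\beta_j(\nu)\beta_{j'}(\nu)$ on the quadratic polynomial $\beta_j\beta_{j'}$, for $j\ne j'$.

These values are not all zero, and their ratios determine $\nu$. So one further point imposes a nonzero condition, and two further points impose independent conditions. This proves $(*)$ and completes the proof of Theorem 1. ∎
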